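\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}{Example}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\norm}[1]{\left\Vert #1\right\Vert}

\title{Pointwise ergodic averages for generalized polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that ergodic averages along arbitrary generalized polynomials converge almost everywhere, for every function in $L^p$, $p>1$, and any number of commuting transformations or flows. The corresponding maximal inequality holds with a constant that does not depend on the coefficients. This extends Bourgain's polynomial ergodic theorem and answers a question of Bergelson and Leibman. Applications to weighted averages, to weakly mixing systems and to multiple averages are given as well.
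\end{abstract}

\maketitle

\section{Introduction}

The pointwise theory of ergodic averages along polynomials was founded by Bourgain. Answering a question of Bellow and Furstenberg, he showed (in \cite{Bo}) that
\begin{equation}\label{E:single}
\frac1N\sum_{n=1}^N f(T^{u(n)}x)
\end{equation}
converges almost everywhere for every integer polynomial $u$, every measure preserving system $(X,\mu,T)$ and every $f\in L^p(\mu)$, $p>1$. He also treated integer parts of real polynomials. For polynomial actions of several commuting transformations see \cite{MT}, and for the current state of the theory see \cite{Mi}. The restriction $p>1$ is necessary already for $u(n)=n^2$ (\cite{BM}).

For convergence in the mean, one can go well beyond polynomials with fixed coefficients. Koutsogiannis (in \cite{K}), following a problem of Frantzikinakis (\cite{F}), used equidistribution on nilmanifolds to treat polynomials whose coefficients vary with the length $N$ of the average. He closed his article by asking for classes of variable polynomial iterates with pointwise convergence. Here we study the classical family of polynomials whose coefficients vary with $n$ itself.

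\begin{definition}
A \emph{generalized polynomial} is a function $u:\N\to\R$ obtained from $n$ and real constants by finitely many additions, multiplications and applications of the integer part $[\cdot]$. Its \emph{complexity} is the least number of operations needed.
\end{definition}

Typical examples are $n[\alpha n]$, $[[\alpha n^2]\beta n]$ and $[n^3\{\alpha n\}]$. Every generalized polynomial has the form $\sum_i a_i(n)n^i$, where the $a_i$ are bounded functions of an orbit on a nilmanifold. Bergelson and Leibman (in \cite{BL}) discovered this connection with nilmanifolds, deduced the mean ergodic theorem along generalized polynomials, and raised the pointwise question.

\begin{problem}[\cite{BL}]\label{P:BL}
Does Bourgain's theorem hold along integer valued generalized polynomials?
\end{problem}

We answer this in the positive.

\begin{theorem}\label{T:intro}
Let $u_1,\ldots,u_\ell$ be integer valued generalized polynomials, and $T_1,\ldots,T_\ell$ commuting invertible measure preserving transformations of a $\sigma$-finite space $(X,\mu)$. Then, for every $f\in L^p(\mu)$, $1<p<\infty$, the averages
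\[
\frac1N\sum_{n=1}^N f\big(T_1^{u_1(n)}\cdots T_\ell^{u_\ell(n)}x\big)
\]
converge for almost every $x\in X$.
\end{theorem}

The closest earlier result that we know of is due to Daskalakis (\cite{Da}). It covers \eqref{E:single} for bounded $f$ and $u(n)=n[n\sqrt k]$, with $k$ rational, through a circle method adapted to this sequence and based on the Green--Tao equidistribution theorem. The next two examples show what has to be dealt with in general.

\begin{example}\label{Ex:1}
The identity $2\sqrt2\,n[\sqrt2 n]=2n^2+[\sqrt2n]^2-\{\sqrt2n\}^2$ shows that the exponential sums of $n[\sqrt2n]$ are large at the irrational frequency $2\sqrt2$. So the major arcs depend on algebraic relations between the coefficients.
\end{example}

\begin{example}\label{Ex:2}
Consider the pair $(n,[n\{\alpha n\}])$ for a Liouville number $\alpha$. Over a very long range of scales, where $\alpha$ behaves like $a/q$, this sequence lies near $q$ lines of different slopes. Its exponential sums then concentrate near $q$ families of lines in different directions, and $q$ is unbounded.
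\end{example}

\subsection*{Notation}
We write $e(x)=e^{2\pi ix}$, $\{x\}=x-[x]$, and $\norm{\nu}$ for the total mass of a measure $\nu$. The Fourier multiplier $m$ applied to $f$ is denoted by $m[f]$. The $r$-variation of a sequence is $V^r(a_j)=\sup(\sum_k|a_{j_{k+1}}-a_{j_k}|^r)^{1/r}$, the supremum being over increasing finite sequences $(j_k)$.

In the proofs all dimensions, degrees and lengths of tuples are bounded. The constants in $\ll$ and $O(\cdot)$ may depend on these bounds, on the ratio $\lambda$ introduced below, and on any subscripts. They never depend on real coefficients. Parameters called $M$ or $K$ are at least $2$.

\section{Main results and applications}

Our most general result allows real valued iterates.

\begin{theorem}\label{T:main}
Let $(T^y)_{y\in\R^\ell}$ be a measure preserving action on a $\sigma$-finite space $(X,\mu)$, let $u=(u_1,\ldots,u_\ell)$ be a tuple of generalized polynomials, and put
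\[
A_Nf(x)=\frac1N\sum_{n=1}^Nf(T^{u(n)}x).
\]
For every $1<p<\infty$ and $f\in L^p(\mu)$:
\begin{itemize}
\item[(i)] $\norm{\sup_N|A_Nf|}_p\le C\norm{f}_p$, where $C$ depends only on $p$, $\ell$ and the complexities of the $u_i$; and
\item[(ii)] $A_Nf$ converges almost everywhere.
\end{itemize}
\end{theorem}

Theorem~\ref{T:intro} follows by passing to the suspension flow on $X\times[0,1)^\ell$, in which integer vectors act only on the first coordinate.

The proof has three ingredients.
\begin{itemize}
\item A Weyl inequality for generalized polynomials (Proposition~\ref{P:Weyl}) shows that every large exponential sum comes from an identity like the one in Example~\ref{Ex:1}.
\item A convexity argument (Proposition~\ref{P:L2}) reduces the many directions of Example~\ref{Ex:2} to one direction at a time. There Bourgain's multi-frequency lemma applies.
\item For $p<2$, a stopping time argument leaves boundedly many relevant scales at each point. We then use the moment method of \cite[Section~7]{Bo}.
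\end{itemize}

\subsection{Single averages}

\begin{corollary}\label{C:weights}
In the setting of Theorem~\ref{T:main}, for every bounded generalized polynomial $v$ the averages $\frac1N\sum_{n\le N}v(n)f(T^{u(n)}x)$ converge almost everywhere.
\end{corollary}

\begin{proof}
We may assume that $|v|\le1/4$. Then $v$ is a uniform limit of linear combinations of the sequences $e(kv(n))$, $k\in\Z$. For such a weight apply Theorem~\ref{T:main}(ii) to the tuple $(u,v)$, the product of $X$ with the rotation flow on $\R/\Z$, and the function $f(x)e(ks)$. Part (i) allows us to pass to the uniform limit.
\end{proof}

In weakly mixing systems we get the expected limit, under an assumption that is clearly necessary.

\begin{corollary}\label{C:wm}
Let $u$ be an integer valued generalized polynomial that takes each value on a set of density zero. If $(X,\mu,T)$ is a weakly mixing probability preserving system and $f\in L^p(\mu)$, $p>1$, then \eqref{E:single} converges to $\int f\,d\mu$ almost everywhere.
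\end{corollary}

This is proved in Section~\ref{S:proofs}.

\subsection{Multiple averages}
Recall that the nilfactor of an ergodic system is an inverse limit of nilsystems (\cite{HK}).

\begin{corollary}\label{C:nil}
Let $(X,\mu,T)$ be an ergodic probability preserving system and $u_1,\ldots,u_\ell$ integer valued generalized polynomials. If $f_1,\ldots,f_\ell\in L^\infty(\mu)$ are measurable with respect to the nilfactor, then
\begin{equation}\label{E:multiple}
\frac1N\sum_{n=1}^Nf_1(T^{u_1(n)}x)\cdots f_\ell(T^{u_\ell(n)}x)
\end{equation}
converges almost everywhere.
\end{corollary}

\begin{proof}
By Theorem~\ref{T:main}(i), convergence is preserved under $L^2$-limits of uniformly bounded $f_i$. So we may assume that $X$ is a nilsystem and the $f_i$ are continuous. The Mal'cev coordinates of $T^kx$ are bounded generalized polynomials in $k\in\Z$ (\cite{BL}). By the Weierstrass theorem, for each $x$ the summand is a uniform limit of bounded generalized polynomials in $n$. These have mean values by Corollary~\ref{C:weights}.
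\end{proof}

\section{Some background material}

\subsection{Nilmanifolds}
A rational vector or polynomial has \emph{height} $M$ if it equals $a/q$, where $1\le q\le M$ and $a$ has integer entries of modulus at most $M$.

A \emph{group of height} $M$ is a space $G=\R^m$ with a nilpotent Lie bracket of height $M$ and the Baker--Campbell--Hausdorff product. A \emph{lattice of height} $M$ is a subgroup $\Gamma$ with $q\Z^m\subseteq\Gamma\subseteq q^{-1}\Z^m$ for some integer $q\le M$. A \emph{subgroup of height} $M$ is a Lie subalgebra together with a basis of height $M$, in whose coordinates it is a group of height $M$. Polynomial maps and their coefficients always refer to these coordinates.

We use the following standard facts for objects of height $M$ (see \cite[Appendix~A]{GT}). The last two follow by clearing denominators.
\begin{itemize}
\item[(N1)] $G/\Gamma$ has an $M^{O(1)}$-rational Mal'cev basis. On balls of radius $M^{O(1)}$, the associated right invariant metric is comparable to the Euclidean one up to a factor $M^{O(1)}$. Every coset $x\Gamma$ has a point of norm at most $M^{O(1)}$, and has at most $M^{O(1)}$ points of norm at most $M$.
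\item[(N2)] Let $\rho:\R\to G$ be a polynomial and $H$ a subgroup, both of height $M$. There are $q\le M^{O(1)}$ and a lattice $\Gamma'$ in $H$ of height $M^{O(1)}$ such that $\rho(n)\Gamma$ depends only on $n\bmod q$, and $\Gamma'\rho(n)\Gamma=\rho(n)\Gamma$.
\item[(N3)] Let $R:\R\times G\to\R$ be a polynomial of height $M$. There are $q\le M^{O(1)}$ and a lattice $\Gamma''\subseteq\Gamma$ of height $M^{O(1)}$ such that, for $n\in\Z$ and $\gamma\in\Gamma$, the value $e(R(n,\gamma))$ depends only on $n\bmod q$ and $\Gamma''\gamma$.
\end{itemize}

A polynomial in $t$, and possibly other variables, is \emph{$(K,N)$-smooth} if each of its terms of degree $i\ge0$ in $t$ has coefficient at most $KN^{-i}$ in modulus.

A polynomial $g:\R\to G$ is \emph{$(K,N)$-irrational} if there is no non-zero homomorphism $\chi:G\to\R$, with integer coefficients of modulus at most $K$, such that
\[
\chi(g(t))=\sum_i\beta_it^i\quad\text{with}\quad\dist(\beta_i,\Z)\le KN^{-i}\ \text{ for all }i\ge1.
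\]
This property persists when $N$ increases.

\begin{theorem}[Green \& Tao, {\cite[Theorem~2.9]{GT}}]\label{T:GT}
There is $A=O(1)$ with the following property. Let $G,\Gamma$ have height $M$, let $g$ be $(M^A,N)$-irrational, and let $P\subseteq[1,N]$ be an arithmetic progression with at least $N/M$ elements. Then every $\Psi:G/\Gamma\to\mathbb C$ of Lipschitz norm at most $M$ satisfies
\[
\Big|\frac1{|P|}\sum_{n\in P}\Psi(g(n)\Gamma)-\int_{G/\Gamma}\Psi\Big|\le\frac1M.
\]
\end{theorem}

The cited theorem is stated for intervals. For a progression one applies it to $g(qn+b)$ and multiplies the resulting character by $d!\,q^d$, where $d$ bounds the degree.

\subsection{Representing generalized polynomials}
We need the following variant of the representation theorem of \cite{BL}, in which all coefficients are bounded.

\begin{lemma}\label{L:rep}
Let $u$ be a tuple of generalized polynomials of bounded complexity. There are a group $G$ and a lattice $\Gamma$ of height $O(1)$, a semialgebraic set $\cF\subseteq G$ in a ball of radius $O(1)$, and polynomials $g:\R\to G$ and $\Phi:\R\times G\to\R^D$ with coefficients $O(1)$, such that for all $n\in\N$:
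\begin{itemize}
\item[(i)] $\Phi(n,w)\in\Z^D$ for every $w\in g(n)\Gamma$;
\item[(ii)] $g(n)\Gamma\cap\cF$ consists of a single point $w_n$; and
\item[(iii)] $u(n)$ is the image of $\Phi(n,w_n)$ under a linear map independent of $n$.
\end{itemize}
\end{lemma}

\begin{proof}
Listing the brackets from the inside out, we write $u(n)$ as a polynomial in $n$ and in integers
\[
m_i(n)=[P_i(n,m_1(n),\ldots,m_{i-1}(n))],\qquad 1\le i\le s,
\]
where the $P_i$ are real polynomials. Reducing the coefficients of $P_i$ modulo $1$ changes $m_i$ by a polynomial in $n,m_1,\ldots,m_{i-1}$. Doing so for $i=1,\ldots,s$ in turn, we may assume that all $P_i$ have coefficients in $[0,1)$ and degree at most $d=O(1)$.

Give the variable $y_i$ the weight $d_i$, where $d_1=1$ and $d_i=dd_{i-1}+1$. Let $G$ be the group of maps
\[
(y_1,\ldots,y_s)\mapsto\big(y_i+v_i(y_1,\ldots,y_{i-1})\big)_{i\le s},
\]
where $v_i$ is a real polynomial of weighted degree less than $d_i$. It is a unipotent group defined over $\mathbb Q$, and we give it exponential coordinates. Let $\Gamma$ consist of the maps whose $v_i$ have integer coefficients, and $\cF$ of those whose $v_i$ have coefficients in $(-1,0]$. Given $x\in G$, there is a unique $\gamma\in\Gamma$ with $x\gamma\in\cF$: one determines the components of $\gamma$ successively. This gives (ii) for any $g$.

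Let $g(t)$ be the map with $v_i=-P_i(t,\cdot)$, and let $\Phi(t,w)$ list all monomials, up to a large enough degree, in $t$ and the coordinates of the point $(g(t)^{-1}w)(0)\in\R^s$. Then (i) holds. The integer point $y=(g(n)^{-1}w_n)(0)$ satisfies $g(n)(y)=w_n(0)\in(-1,0]^s$. This says that $y_i=m_i(n)$ for all $i$, and (iii) follows.
\end{proof}

\subsection{Sets of frequencies}
For a tuple $\theta=(\theta_1,\ldots,\theta_s)$ of real numbers put
\[
\Lambda(\theta,K)=\{a\cdot\theta:\ a\in\mathbb Q^s\text{ has height }K\}.
\]
This set has $K^{O(1)}$ elements, but they have very few orders of magnitude.

\begin{lemma}\label{L:magnitude}
The numbers $\log|a|$, for $0\ne a\in\Lambda(\theta,K)$, lie in $O(1)$ intervals of length $O(\log K)$.
\end{lemma}

\begin{proof}
By Cramer's rule, any $s+1$ non-zero elements satisfy a non-trivial linear relation with integer coefficients of size $K^{O(1)}$. The largest element that occurs in it is at most $K^{O(1)}$ times another one that occurs. So, for a large constant $C$, a maximal set of elements whose logarithms are $C\log K$-separated has at most $s$ members.
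\end{proof}

\begin{lemma}[Bourgain, \cite{Bo}]\label{L:Bourgain}
Let $\Lambda\subseteq\R$ have at most $K$ elements, let $v\in\R^D$, and for $l\in\Z$ let $\Pi_l$ be the indicator of $\{\xi\in\R^D:\dist(\xi\cdot v,\Lambda)<2^{-l}\}$. Then, for $r\ge3$,
\[
\norm{V^r(\Pi_l[f])}_2\ll K^{3/r}(\log K)^2\norm f_2 .
\]
\end{lemma}

\begin{proof}
By Fubini's theorem and scaling we may take $D=1$ and $v=1$. The multi-frequency lemma of \cite[Section~4]{Bo} states that $\norm{\sup_l|\Pi_l[f]|}_2\ll(\log K)^2\norm f_2$. For a single frequency, $\norm{V^3(\Pi_l[f])}_2\ll\norm f_2$ by \cite[Section~3]{Bo} (the sharp and smooth cutoffs differ by a square function). Splitting $\hat f$ according to the nearest point of $\Lambda$ gives the bound $O(K)$ for $V^3$ in general. Now use $V^r\le(V^3)^{3/r}(2\sup)^{1-3/r}$ and H\"older's inequality.
\end{proof}

\section{Equidistribution and the major arcs}

Fix $1<\lambda\le2$ and put $N_j=\lambda^j$, $j\ge0$. We work with the following smoothed form of our averages.

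\begin{definition}
A \emph{datum of size} $M$ is a tuple $\cD=(G,\Gamma,g,\cP,\phi,\Phi)$, where:
\begin{itemize}
\item $G$ and $\Gamma$ have height $M$;
\item $g:\R\to G$ and $\Phi:\R\times G\to\R^D$ are polynomials with coefficients at most $M$ in modulus;
\item $\cP$ is a residue class of modulus at most $M$; and
\item $\phi:G\to[0,M]$ is $M$-Lipschitz and supported in the ball of radius $M$.
\end{itemize}
Its measures are
\[
\nu_j=\frac1{N_j}\sum_{n\in\cP\cap[1,N_j]}\ \sum_{w\in g(n)\Gamma}\phi(w)\,\delta_{\Phi(n,w)} .
\]
We call $\cD$ \emph{$K$-irrational at $j$} if $g$ is $(K,N_j)$-irrational and $N_j\ge K$.
\end{definition}

By (N1) we have $\norm{\nu_j}\le M^{O(1)}$.

\subsection{Reduction to irrational data}
The next lemma is a version of the factorization theorem of \cite{GT} that covers all scales at once.

\begin{lemma}\label{L:factor}
Let $G$ have height $M$, let $g:\R\to G$ have coefficients at most $M$, and let $A\ge1$. Then $[1,\infty)$ splits into at most $\dim G+1$ intervals, for each of which there are $M\le M_1\le M^{O_A(1)}$, a subgroup $H$ of height $M_1$, and a factorization $g=\eps h\rho$ into polynomials such that:
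\begin{itemize}
\item[(i)] $\rho$ has height $M_1$, and $h:\R\to H$ has coefficients at most $M_1$; and
\item[(ii)] for every $N$ in the interval, $\eps$ is $(M_1,N)$-smooth and $h$ is $(M_1^A,N)$-irrational in $H$.
\end{itemize}
\end{lemma}

\begin{proof}
Start with $H=G$, $h=g$, $M_1=M$ and the interval $[1,\infty)$. At each stage, those $N$ in the current interval for which $h$ is not $(M_1^A,N)$-irrational form an initial segment. The rest of the interval is finished.

Only finitely many homomorphisms $\chi$ are involved, so one of them witnesses the failure on the whole segment. Write $\chi\circ h=\beta'+\beta''$, where $\beta''\in\Z[t]$ and $\beta'$ is $(M_1^{O(A)},N)$-smooth on the segment. Choose $Y\in H$ of height $M_1^{O(A)}$ with $\chi(Y)=1$. Replace $\eps,h,\rho$ by
\[
\eps\cdot(\beta'Y),\qquad(-\beta'Y)\cdot h\cdot(-\beta''Y),\qquad(\beta''Y)\cdot\rho,
\]
replace $H$ by $\ker\chi$ and $M_1$ by $M_1^{O(A)}$, and continue on the segment. The dimension drops each time, and in the trivial group irrationality is automatic.
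\end{proof}

\begin{lemma}\label{L:pieces}
Let $\cD$ have size $M$, and let $A$ be large. Apart from $O_A(\log M)$ values, the indices $j$ split into $O(1)$ intervals $\cJ$. For each $\cJ$ there are $M\le M_1\le M^{O_A(1)}$, at most $M_1$ data $\cD_\omega=(H,\Gamma',h,\cP_\omega,\phi_\omega,\Phi_\omega)$ of size $M_1$, with measures $\nu_j^\omega$, and numbers $\pi_\omega\ge1/M_1$, such that for all $j\in\cJ$:
\begin{itemize}
\item[(i)] every $\cD_\omega$ is $M_1^A$-irrational at $j$;
\item[(ii)] $\sum_\omega\nu_j^\omega-\nu_j$ is a positive measure of mass at most $1/M$;
\item[(iii)] $\norm{\nu_j^\omega}\le\pi_\omega$ and $\sum_\omega\pi_\omega\le\norm{\nu_j}+3$;
\item[(iv)] the coefficients of all $\Phi_\omega$ lie in $\Lambda(\theta',M_1)^D$ for one tuple $\theta'$; and
\item[(v)] $\Phi_\omega(0,\cdot)$ varies by at most $1$ on the support of $\phi_\omega$.
\end{itemize}
\end{lemma}

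\begin{proof}
Apply Lemma~\ref{L:factor} with a large constant multiple of $A$. Fix one of its intervals and call its parameter $L$. All exponents $O(1)$ below are independent of $A$.

Take $\Gamma'$ from (N2), and split $\cP$ into residue classes on which $\rho(n)\Gamma$ is constant. On such a class, $\rho(n)\Gamma$ is a disjoint union of orbits $\Gamma'\sigma$, so
\begin{equation}\label{E:orbits}
g(n)\Gamma=\bigsqcup_\sigma\{\eps(n)w\sigma:\ w\in h(n)\Gamma'\}.
\end{equation}
An orbit matters only if $\phi(\eps(n)w\sigma)\ne0$ for some $w\in H$ and some $n$ in range. By (N1) for $H/\Gamma'$, it then has a representative $\sigma$ of norm $L^{O(1)}$, hence of height $L^{O(1)}$. So $L^{O(1)}$ orbits matter, and for each of them only points $w$ of norm $L^{O(1)}$ do. Let $\phi_0:H\to[0,1]$ be a $1$-Lipschitz cutoff equal to $1$ on these points.

Let $\beta=L^{-C}$ for a large constant $C$. If the interval is bounded, discard its last $O(\log L)$ indices $j$; otherwise $\eps$ is constant. By smoothness, for the remaining $j$ and all $n\le N_j$,
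\[
|\phi(\eps(n)w\sigma)-\phi(\eps(0)w\sigma)|\le\beta\phi_0(w).
\]
To each class and each $\sigma$ attach the weight $\phi(\eps(0)w\sigma)+\beta\phi_0(w)$ and the polynomial $\Phi(t,\eps(t)w\sigma)$. Then (ii) holds if $C$ is large. Property (iv) holds with $\theta'$ the list of monomials of bounded degree in the coefficients of $\Phi$ and $\eps$. We obtain (v) by splitting each weight with a partition of unity at scale $L^{-O(1)}$.

Let $M_1=L^{O(1)}$ bound the number and sizes of the pieces, and discard the $j$ with $N_j<M_1^A$. This gives (i). By Theorem~\ref{T:GT}, $\norm{\nu_j^\omega}$ is within $1/M_1$ of a number $\pi'_\omega\ge0$ independent of $j$. So (iii) holds with $\pi_\omega=\pi_\omega'+1/M_1$.
\end{proof}

\subsection{A Weyl inequality}

\begin{proposition}\label{P:Weyl}
There is $A=O(1)$ with the following property. Let $\cD$ have size $M$ and be $M^A$-irrational at $j$, put $N=N_j$, and let $Z:\R\times G\to\R$ be a polynomial with coefficients at most $M$. If
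\begin{equation}\label{E:large}
\Big|\frac1N\sum_{n\in\cP\cap[1,N]}\ \sum_{w\in g(n)\Gamma}\phi(w)\,e(Z(n,w))\Big|\ge\frac1M,
\end{equation}
then
\begin{equation}\label{E:identity}
Z(t,w)=R\big(t,g(t)^{-1}w\big)+S(t,w),
\end{equation}
where $R$ and $S$ are polynomials of degree $O(1)$, $R$ has height $M^{O(1)}$, and $S$ is $(M^{O(1)},N)$-smooth.
\end{proposition}

\begin{proof}
Let $G$ act on functions on $G$ by $(xv)(w)=v(x^{-1}w)$. Let $V$ be the span of the translates of all polynomials of degree at most $\deg Z$. It is a rational space of polynomials of bounded degree, it contains the constants, and $G$ acts on it unipotently. Form the semidirect product $\tilde G=V\rtimes G$, with
\[
(v,x)(v',x')=(v+xv',xx'),\qquad\tilde\Gamma=\{(v,\gamma):\ \gamma\in\Gamma,\ v(\Gamma)\subseteq\Z\}.
\]
In exponential coordinates, $\tilde G$ and $\tilde\Gamma$ have height $M^{O(1)}$. The function
\[
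\Psi(v,x)=\sum_{w\in x\Gamma}\phi(w)\,e(v(w))
\]
is right $\tilde\Gamma$-invariant, with Lipschitz norm $M^{O(1)}$ on $\tilde G/\tilde\Gamma$. The inner sum in \eqref{E:large} equals $\Psi(\tilde g(n))$, where $\tilde g(t)=(Z(t,\cdot),g(t))$.

Apply Lemma~\ref{L:factor} to $\tilde g$ at the scale $N$, with a large constant $A'$. We get $\tilde g=\eps\tilde h\rho$, a subgroup $\tilde H$ and a parameter $M_1=M^{O(1)}$. Write $\eps=(\eps_V,\eps_G)$ and $\rho=(\rho_V,\rho_G)$. We take $A$ large in terms of $A'$.

\smallskip
\noindent\textbf{Step 1: $\tilde H$ projects onto $G$.} Otherwise its projection lies in the kernel of a non-zero homomorphism $\chi$ with integer coefficients of size $M_1^{O(1)}$. Then $\chi\circ g=\chi\circ\eps_G+\chi\circ\rho_G$. After multiplying $\chi$ by the denominator of the last term, this contradicts the irrationality of $g$.

\smallskip
\noindent\textbf{Step 2: $\tilde H\cap V=0$.} By Step 1, $\tilde H\cap V$ is a $G$-invariant subspace of $V$. Suppose that it is non-zero. By unipotence it contains a non-zero invariant function, so it contains the constants. A constant $s$ is central in $\tilde G$, and translation by it multiplies $\Psi$ by $e(s)$.

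Split $\cP\cap[1,N]$ into progressions of length at least $N/M_1^{O(1)}$, on each of which $\rho(n)\tilde\Gamma=\sigma\tilde\Gamma$ with $\sigma$ of height $M_1^{O(1)}$, and $\eps(n)$ stays within $M_1^{-C}$ of a point $\eps_0$. Here $C$ is a large constant. By (N2), the function $y\mapsto\Psi(\eps_0y\sigma)$ is defined on the quotient of $\tilde H$ by a lattice of height $M_1^{O(1)}$. It has Lipschitz norm $M_1^{O(1)}$ there, and its integral is zero because $\tilde H$ contains the constants. For large $A'$, Theorem~\ref{T:GT} shows that the left side of \eqref{E:large} is less than $1/M$, a contradiction.

\smallskip
\noindent\textbf{Step 3: the identity.} By the first two steps, $\tilde H=\{(c(x),x):x\in G\}$, where $c:G\to V$ is a polynomial of height $M^{O(1)}$ with $c(xx')=c(x)+xc(x')$. Let $U(w)$ be the value of the function $c(w^{-1})$ at the identity of $G$. Evaluating $c(w^{-1}x)=c(w^{-1})+w^{-1}c(x)$ at the identity gives $U(x^{-1}w)=U(w)+c(x)(w)$. In other words,
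\[
c(x)=xU-U.
\]
Write $\tilde h=(hU-U,h)$, so that $\eps_Gh=g\rho_G^{-1}$. The $V$-component of $\tilde g=\eps\tilde h\rho$ now reads
\[
Z(t,\cdot)=(\eps_V-\eps_GU)+g\,\rho_G^{-1}(U+\rho_V).
\]
This is \eqref{E:identity}, with $S(t,\cdot)=\eps_V-\eps_GU$ and $R(t,\cdot)=\rho_G^{-1}(U+\rho_V)$.
\end{proof}

Write $\Phi(t,w)=\sum_{i,\alpha}v_{i\alpha}t^iw^\alpha$. We let $(i,\alpha)$ run up to the degree bound in \eqref{E:identity}, so some $v_{i\alpha}$ may vanish.

\begin{corollary}\label{C:arcs}
There are $A,C=O(1)$ and a tuple $\theta$, depending only on $g$, with the following property. Let $\cD$ have size $M$ and be $M^A$-irrational at $j$, let $|\xi|\le M$, and put $K=M^C$ and $\Lambda=\Lambda(\theta,K)$.
\begin{itemize}
\item[(i)] If $|\hat\nu_j(\xi)|\ge1/M$, then $\dist(\xi\cdot v_{i\alpha},\Lambda)\le KN_j^{-i}$ for all $i,\alpha$.
\item[(ii)] If $|\hat\nu_{j+1}(\xi)-\hat\nu_j(\xi)|\ge1/M$, then for some $i\ge1$, some $\alpha$ and some $a\in\Lambda$,
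\begin{equation}\label{E:critical}
K^{-1}\le N_j^i\,|\xi\cdot v_{i\alpha}-a|\le K.
\end{equation}
\end{itemize}
\end{corollary}

\begin{proof}
Let $\theta$ list the monomials of suitably bounded degree in the coefficients of $g$. In both cases Proposition~\ref{P:Weyl} applies to $Z=-\xi\cdot\Phi$, at $j$ or at $j+1$, with a power of $M$ in place of $M$. The coefficients of $R(t,g(t)^{-1}w)$ lie in $\Lambda$. Comparing coefficients in \eqref{E:identity} gives (i).

In case (ii), suppose that \eqref{E:critical} never holds. Then every term of $S$ of degree $i\ge1$ in $t$ has coefficient less than $K^{-1}N_j^{-i}$. For large $C$ we may replace $S(n,w)$ by $S(0,w)$ in both $\hat\nu_j(\xi)$ and $\hat\nu_{j+1}(\xi)$, with errors less than $1/(4M)$. The inner sum becomes $\Psi_n(g(n))$, where
\[
\Psi_n(x)=\sum_{\gamma\in\Gamma}\phi(x\gamma)\,e\big(S(0,x\gamma)+R(n,\gamma)\big).
\]
By (N3), $\Psi_n$ is periodic in $n$ with period $M^{O(1)}$, and is a function on $G/\Gamma''$ of Lipschitz norm $M^{O(1)}$. By Theorem~\ref{T:GT}, applied on each residue class, both averages are within $1/(4M)$ of the same number. This contradicts the hypothesis.
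\end{proof}

\section{The $L^2$ estimate}

In each dimension fix a smooth probability density $\kappa$ supported in $[-1/4,1/4]^D$. For a datum $\cD$ put
\[
\mu_j=\nu_j*\kappa,\qquad\Delta_j=\hat\mu_{j+1}-\hat\mu_j .
\]
We sort the increments $\Delta_j(\xi)$ by size. No irrationality is assumed in this section.

\begin{proposition}\label{P:L2}
There is $r=O(1)$ such that the following holds for every datum of size $M$ and every $0<\delta\le1/M$.
\begin{itemize}
\item[(i)] For every tuple $\vartheta$, there are $O(\log(1/\delta))$ indices $j$ such that $|\Delta_j(\xi)|>\delta$ for some $\xi\in\Lambda(\vartheta,1/\delta)^D$. In particular, this bound holds for each single $\xi$.
\item[(ii)] If $m_j$ are multipliers with $|m_j|\le1_{\{|\Delta_j|>\delta\}}$, then
\[
\Big\|V^r\Big(\sum_{j<J}m_j[f]:\ J\ge0\Big)\Big\|_2\le M^{O(1)}\delta^{-3/4}\norm f_2 .
\]
\end{itemize}
\end{proposition}

\begin{proof}
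By the decay of $\hat\kappa$, there is $M'=\delta^{-O(1)}$, $M'\ge16/\delta$, such that $|\Delta_j(\xi)|>\delta$ forces $|\xi|\le M'$. Apply Lemma~\ref{L:pieces} with $M'$ in place of $M$. A fixed set of $O(\log(1/\delta))$ indices is harmless in both parts. So we fix one interval $\cJ$ and consider only $j$ with $j,j+1\in\cJ$.

Apply Corollary~\ref{C:arcs} to the pieces $\cD_\omega$, with $M_1^2$ in place of $M$. This gives $K=\delta^{-O(1)}$ and one set $\Lambda$ for all pieces, since they share $h$. Call $\omega$ \emph{critical} for $(j,\xi)$ if \eqref{E:critical} holds for some coefficient of $\Phi_\omega$. Let $\pi(j,\xi)$ be the sum of $\pi_\omega$ over the critical $\omega$. For $|\xi|\le M'$, the other pieces contribute at most $M_1\cdot M_1^{-2}$ to $|\Delta_j(\xi)|$. Hence $|\Delta_j(\xi)|\le3/M'+2\pi(j,\xi)$, and
\begin{equation}\label{E:many}
|\Delta_j(\xi)|>\delta\quad\Longrightarrow\quad\pi(j,\xi)\ge\delta/4 .
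\end{equation}

For $\xi\in\Lambda(\vartheta,1/\delta)^D$, Lemma~\ref{L:pieces}(iv) shows that the numbers $\xi\cdot v_{i\alpha}-a$, for all pieces together, lie in a single set $\Lambda(\theta'',\delta^{-O(1)})$. By Lemma~\ref{L:magnitude}, \eqref{E:critical} can hold for only $O(\log(1/\delta))$ values of $j$. This proves (i).

We turn to (ii). Using Lemma~\ref{L:magnitude} again, discard the $O(\log K)$ indices $j$ for which $K^{-2}\le N_j^i|a-a'|\le K^2$ for some $i\ge1$ and $a,a'\in\Lambda$. For the remaining $j$, \eqref{E:critical} implies
\begin{equation}\label{E:nearest}
(2K)^{-1}\le N_j^i\dist(\xi\cdot v_{i\alpha},\Lambda)\le K.
\end{equation}
Indeed, the nearest point $a'$ satisfies $N_j^i|a-a'|\le2K$, and therefore $N_j^i|a-a'|<K^{-2}$.

By (i), $\sum_{j<J}m_j$ is a sum of $O(\log K)$ multipliers of the form $m(\xi)1_{\{t(\xi)<J\}}$, where $|m|\le1$ and $|\Delta_{t(\xi)}(\xi)|>\delta$ whenever $m(\xi)\ne0$. Fix one of them and write
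\[
m=\sum_\omega\pi_\omega m^\omega,\qquad m^\omega(\xi)=\frac{m(\xi)}{\pi(t(\xi),\xi)}\,1_{\{\omega\text{ is critical for }(t(\xi),\xi)\}} .
\]
By \eqref{E:many},
\begin{equation}\label{E:convex}
\sum_\omega\pi_\omega|m^\omega(\xi)|^2\le4/\delta .
\end{equation}

Fix $\omega$. Split the support of $m^\omega$ into $O(1)$ sets according to a pair $(i,\alpha)$ for which \eqref{E:nearest} holds with $j=t(\xi)$. Define $l(\xi)\in\Z$ by $2^{-l(\xi)-1}\le\dist(\xi\cdot v_{i\alpha},\Lambda)<2^{-l(\xi)}$. By \eqref{E:nearest}, the integer $t(\xi)-[l(\xi)/(i\log_2\lambda)]$ takes $O(\log K)$ values, and we split further according to its value. On each resulting set, $t(\xi)$ is a non-decreasing function of $l(\xi)$. So $1_{\{t(\xi)<J\}}=1-\Pi_{l_J}(\xi)$ there, for a non-decreasing sequence $(l_J)$. Lemma~\ref{L:Bourgain} gives
\[
\norm{V^r\big((m^\omega1_{\{t<J\}})[f]\big)}_2\ll K^{O(1/r)}(\log K)^3\norm{m^\omega[f]}_2 .
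\]
Finally, by the Cauchy--Schwarz inequality, Lemma~\ref{L:pieces}(iii) and \eqref{E:convex},
\[
\sum_\omega\pi_\omega\norm{m^\omega[f]}_2\le\Big(\sum_\omega\pi_\omega\Big)^{1/2}\Big(\sum_\omega\pi_\omega\norm{m^\omega[f]}_2^2\Big)^{1/2}\le M^{O(1)}\delta^{-1/2}\norm f_2 .
\]
Since $K=\delta^{-O(1)}$, part (ii) follows for large $r$.
\end{proof}

Apply (ii) to $m_j=(2\delta')^{-1}\Delta_j1_{\{\delta'<|\Delta_j|\le2\delta'\}}$ and sum over $\delta'=\delta/2,\delta/4,\ldots$ For $\delta\le1/M$ this gives
\begin{equation}\label{E:tail}
\Big\|V^r\Big(\sum_{j<J}(\Delta_j1_{\{|\Delta_j|\le\delta\}})[f]\Big)\Big\|_2\le M^{O(1)}\delta^{1/4}\norm f_2 .
\end{equation}
Using (ii) once more for the increments larger than $1/M$, we obtain
\begin{equation}\label{E:variation}
\norm{V^r(\mu_J*f)}_2\le M^{O(1)}\norm f_2 .
\end{equation}

\section{The estimate near $L^1$}

In this section $\lambda=2$, and $I=\{(i,\alpha):1\le i\le d,\ |\alpha|\le d\}$ for some $d=O(1)$.

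\begin{proposition}\label{P:Lp}
For every integer $k\ge2$ there is $A=O_k(1)$ with the following property. Let $\cD$ have size $M$, with $\Phi(t,w)=(ct^iw^\alpha)_{(i,\alpha)\in I}$ for some integer $1\le c\le M$. Let $\cJ$ be an interval on which $\cD$ is $M^A$-irrational and $\norm{\nu_j}\le1$. Then, for all sets $E,F\subseteq\R^I$ of finite measure,
\begin{equation}\label{E:restricted}
\int_F\sup_{j\in\cJ}\mu_j*1_E\ll_k(\log M)^2\Big(|E|^{1-1/k}|F|^{1/k}+\frac{|F|}M\Big).
\end{equation}
\end{proposition}

\begin{proof}
All constants may depend on $k$. We may assume that $\cJ$ is finite. We may also assume $|E|\le|F|$, since the left side is at most $|F|$.

With $\theta$ as in Corollary~\ref{C:arcs}, define the major arcs
\[
\fM_j(K)=\{\xi\in\R^I:\ \dist(\xi_{i\alpha},\Lambda(\theta,K))\le K2^{-ij}\text{ for all }(i,\alpha)\in I\}.
\]
They decrease with $j$. We use two properties.
\begin{itemize}
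\item[(W)] For each $\delta=M^{-O(1)}$ there is $K=M^{O(1)}$ such that $|\hat\mu_j|\le\delta$ outside $\fM_j(K)$, for all $j\in\cJ$.
\item[(C)] For each $K=M^{O(1)}$ there is $t=O(\log M)$ such that, after cutting $\cJ$ into $O(\log M)$ intervals, we have $|\hat\mu_{j'}-\hat\mu_{j''}|\le3/K$ on $\fM_{j+t}(K)$ whenever $j',j''\le j$ lie in the same interval.
\end{itemize}
Property (W) follows from Corollary~\ref{C:arcs}(i) and the decay of $\hat\kappa$, provided that $A$ is large.

For (C), cut at each $j$ for which $|\Delta_j(a)|>(KM)^{-C}$ for some $a\in\Lambda(\theta,K)^I$, with $C$ a large constant. By Proposition~\ref{P:L2}(i) there are $O(\log M)$ cuts. By the same statement at all smaller dyadic thresholds, the remaining $|\Delta_j(a)|$ sum to at most $1/K$ for each $a$. Also, $\mu_{j'}$ is supported where $|y_{i\alpha}|\le M^{O(1)}2^{ij'}$. So, for a suitable $t$, moving from a point of $\fM_{j+t}(K)$ to the nearest $a$ changes $\hat\mu_{j'}$ and $\hat\mu_{j''}$ by at most $1/K$.

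We invoke (W) and (C) boundedly many times, with exponents that do not depend on $\cJ$. So we can make all the cuts in advance. It then suffices to prove \eqref{E:restricted}, with a single power of $\log M$, for one resulting interval $\cJ=[j_0,J]$.

\medskip
\noindent\textbf{Step 1: selecting few boxes.} A \emph{box of level $j$} is a box of the standard grid with side $2^{ij}$ in the coordinate $(i,\alpha)$. These grids are nested. We write $j(Q)$ for the level of $Q$, and $\mathbb E_j$ for averaging over the boxes of level $j$. We will find a family of \emph{marked} boxes, of total volume at most $M^{O(1)}|E|$, and a measurable map $\tau:F\to\cJ$ such that
\begin{equation}\label{E:select}
\int_F\sup_{j\in\cJ}\mu_j*1_E\le\int_F\mu_{\tau(x)}*1_E(x)\,dx+O(|F|/M),
\end{equation}
and such that, unless $\tau(x)=J$, the box of level $\tau(x)$ containing $x$ is marked.

Let $\delta_0=M^{-O(1)}$ and write $\mu_j*1_E=\mu_J*1_E-b_j-s_j$, where
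\[
b_j=\sum_{j\le j'<J}(\Delta_{j'}1_{\{|\Delta_{j'}|>\delta_0\}})[1_E]
\]
and $s_j$ collects the smaller increments. By \eqref{E:tail} we can choose $\delta_0$ so that $\norm{\sup_j|s_j|}_2\le|E|^{1/2}/M$. Then $\int_F\sup_j|s_j|\le|F|/M$.

By Proposition~\ref{P:L2}(i), $|\hat b_j|\ll(\log M)|\hat1_E|$. By (W), $\hat b_j$ is supported in $\fM_j(K_0)$ for some $K_0=M^{O(1)}$, and we may take $K_0\ge3/\delta_0$. By (C), $\hat b_j=\hat b_{j_0}$ on $\fM_{j+t_0}(K_0)$ for some $t_0=O(\log M)$.

Partition $\R^I$ into cells $\Omega_a$ according to the coordinatewise nearest point $a\in\Lambda(\theta,K_0)^I$. Put $f_a(x)=e(-a\cdot x)\,1_{\Omega_a}[b_{j_0}](x)$. Choose a Schwartz function $\psi$ with $\hat\psi=1$ on $[-\frac12,\frac12]^I$ and $\hat\psi=0$ outside $[-1,1]^I$, and let $\hat\psi_j(\xi)=\hat\psi((2^{ij}\xi_{i\alpha}))$. Then
\[
b_j(x)=\sum_ae(a\cdot x)\,\psi_{j+t_0}*f_a(x)+z_j(x),\qquad\hat z_j=\sum_a1_{\Omega_a}\big(1-\hat\psi_{j+t_0}(\cdot-a)\big)\hat b_j .
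\]
If $\xi\in\Omega_a$ and $\hat z_j(\xi)\ne0$, then $\max_{i,\alpha}2^{ij}|\xi_{i\alpha}-a_{i\alpha}|$ lies between $2^{-dt_0-1}$ and $K_0$. For each $\xi$ this happens for $O(\log M)$ values of $j$. Hence $\sum_j\norm{z_j}_2^2\le M^{O(1)}|E|$.

We now use two standard estimates. The first is Bernstein's inequality: if $\hat f$ is supported in a translate of $\{|\xi_{i\alpha}|\le K2^{-ij}\}$, then $\sum_{j(Q)=j}|Q|\sup_Q|f|^2\le K^{O(1)}\norm f_2^2$. We apply it to each cell of $z_j$. The second is
\[
\sum_Q|Q|\sup_Q\big|\psi_{j(Q)+t_0}*f-\mathbb E_{j(Q)}f\big|^2\ll t_0^2\norm f_2^2 .
\]
It follows from $\sum_j\norm{\psi_j*f-\mathbb E_jf}_2^2\ll\norm f_2^2$ (\cite[Section~3]{JSW}), by applying Bernstein's inequality and Plancherel's theorem to $(\psi_{j+t_0}-\psi_j)*f$ and to the derivatives $2^{ij}\partial_{i\alpha}\psi_j*f$. Together they give
\[
b_j(x)=\sum_ae(a\cdot x)\,\mathbb E_jf_a(x)+z_j'(x),\qquad\sum_Q|Q|\sup_Q|z'_{j(Q)}|^2\le M^{O(1)}|E|.
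\]

Run the $\ell^2$-valued martingale $(\mathbb E_jf_a)_a$ downwards from level $J$, with initial reference value $0$. Stop, and update the reference value, each time the martingale differs from it by more than $(M\,\#\Lambda(\theta,K_0)^I)^{-1}$. By the orthogonality of martingale differences, the stopping boxes have total volume at most $M^{O(1)}|E|$.

Call $Q$ \emph{bad} if it is a stopping box or if $\sup_Q|z'_{j(Q)}|>1/M$. Mark the bad boxes and their children. Suppose that $j<J$ and the box of level $j$ containing $x$ is unmarked. Let $j'>j$ be the least level at which the box containing $x$ is marked, or $j'=J$ if there is none. No box containing $x$ at the levels $j,\ldots,j'$ is bad, because children of bad boxes are marked. Therefore $|b_j(x)-b_{j'}(x)|\le4/M$. Applying this to the level at which the supremum is attained gives \eqref{E:select}.

\medskip
\noindent\textbf{Step 2: localization.} The points with $\tau(x)=J$ contribute at most $|E|$ to \eqref{E:select}, and we remove them.

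Choose $L=M^{O(1)}$ so that $\mu_j$ is supported in $Y_j=\{|y_{i\alpha}|\le2^{ij}L/M\}$. From now on use the nested grids with sides $2^{ij}L$, translated by a common random vector. For each $x$, the set $x+Y_{\tau(x)}$ lies in a single box of level $\tau(x)$ with probability $1-O(1/M)$. Fix a translation for which this fails on a subset of $F$ of measure $O(|F|/M)$, and remove that subset.

Let $\cQ$ be the family of new boxes that arise from the remaining points, and $F_Q$ the set of points that give rise to $Q$. The sets $F_Q$ are disjoint. Each $Q\in\cQ$ meets a marked box of the same level, so $\sum_{Q\in\cQ}|Q|\le B|F|/M$ for some $B=M^{O(1)}$. Finally remove the boxes that are contained in more than $B$ members of $\cQ$. Their union has measure at most $|F|/M$.

Let $\tilde\mu_j$ be the reflection of $\mu_j$, and put
\[
\Theta_Q=\tilde\mu_{j(Q)}*1_{F_Q},\qquad\Theta=\sum_{Q\in\cQ}\Theta_Q .
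\]
Then $0\le\Theta_Q\le1_Q$, $\Theta\le B$ and $\int\Theta\le|F|$. What remains of the integral in \eqref{E:select} is $\int_E\Theta\le|E|^{1-1/k}\norm\Theta_k$. It suffices to show that
\begin{equation}\label{E:moment}
\norm\Theta_k\ll(\log M)|F|^{1/k}.
\end{equation}

\medskip
\noindent\textbf{Step 3: the moment estimate.} As in \cite[Section~7]{Bo}, we approximate the factors of a power with successively higher precision.

For $1\le l\le k-1$ we choose $\delta_l=M^{-O(1)}$ as described below, and take $K_l$ from (W). Let $\Theta_Q^{(l)}$ be the Fourier projection of $\Theta_Q$ to $\fM_{j(Q)}(K_l)$. Then
\[
\norm{\Theta_Q-\Theta_Q^{(l)}}_2\le\delta_l|Q|^{1/2},\qquad\big\|\widehat{\Theta_Q^{(l)}}\big\|_1\le|\fM_{j(Q)}(K_l)|^{1/2}|Q|^{1/2}\le W_l/B
\]
for some $W_l=M^{O(1)}$ that depends on $\delta_l$ but not on $Q$. Define
\[
\mathcal E=\sum_{l=1}^{k-1}W_1\cdots W_{l-1}B^k\sum_{Q\in\cQ}1_Q\big|\Theta_Q-\Theta_Q^{(l)}\big| .
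\]
The inner sum has integral at most $\delta_lB|F|$. So we can choose $\delta_1,\ldots,\delta_{k-1}$, in this order, so that $\int\mathcal E\le|F|/B$.

Next take $K=M^{O(1)}$ with $K\ge W_1\cdots W_{k-1}$ and with $\fM_j(K_1)+\cdots+\fM_j(K_{k-1})\subseteq\fM_j(K)$ for all $j$. Let $t\ge1$ be given by (C) for this $K$.

For $Q\in\cQ$, let $\Xi_Q$ be the sum of $\Theta_{Q'}$ over the boxes $Q'\in\cQ$ with $Q'\supseteq Q$ and $j(Q')\ge j(Q)+t$. Define $\Xi_Q^{(l)}$ in the same way from the $\Theta_{Q'}^{(l)}$. Telescoping along the boxes that contain a given point, we get $\Theta^k\le k\sum_Q\Theta_Q(\Xi_Q+t)^{k-1}$. Hence
\begin{equation}\label{E:expand}
\int\Theta^k\ll t^{k-1}|F|+\sum_Q\int_{F_Q}\mu_{j(Q)}*\Xi_Q^{k-1}.
\end{equation}

Put $P_Q=\prod_{l=1}^{k-1}\Xi_Q^{(l)}$. Replacing the factors one at a time, and using $\Xi_Q\le B$ and $|\Xi_Q^{(l)}|\le W_l$, we see that $|\Xi_Q^{k-1}-P_Q|\le\mathcal E$ on $Q$. Moreover, $\hat P_Q$ is supported in $\fM_{j(Q)+t}(K)$ and $\|\hat P_Q\|_1\le K$. So (C) gives $|(\mu_{j(Q)}-\mu_{j_0})*P_Q|\le3$ everywhere.

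At a point of $F_Q$, convolution with $\mu_{j(Q)}$ or $\mu_{j_0}$ only involves values on $Q$. Since $\Xi_Q\le\Theta$, on $F_Q$ we have
\[
\mu_{j(Q)}*\Xi_Q^{k-1}\le\mu_{j_0}*\Theta^{k-1}+3+\mu_{j(Q)}*\mathcal E+\mu_{j_0}*\mathcal E .
\]
Integrate over $F_Q$ and sum over $Q$. The last two terms give at most $\int\Theta\mathcal E+\int\mathcal E\le2|F|$. By \eqref{E:expand} and H\"older's inequality,
\[
\norm\Theta_k^k\ll t^{k-1}|F|+|F|^{1/k}\norm\Theta_k^{k-1}.
\]
As $\norm\Theta_k$ is finite and $t=O(\log M)$, this proves \eqref{E:moment}.
\end{proof}

\section{Proof of main results}\label{S:proofs}

Take $G,\Gamma,\cF,g,\Phi$ from Lemma~\ref{L:rep}. By part (iii) of that lemma, $T^{u(n)}=\mathsf S^{\Phi(n,w_n)}$ for a measure preserving action $\mathsf S$ of $\Z^D$. Every compactly supported Lipschitz function $\phi\ge0$ gives a datum $(G,\Gamma,g,\Z,\phi,\Phi)$, whose measures $\nu_j$ live on $\Z^D$. By Calder\'on's transference principle (\cite{Ca}), maximal and variational inequalities for these measures on $\ell^p(\Z^D)$ pass to $\mathsf S$.

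\begin{proof}[Proof of Theorem~\ref{T:main}(i)]
Take $\lambda=2$ and $\phi\ge1_\cF$, so that the datum has size $M_0=O(1)$. By positivity it suffices to bound $\sup_j\nu_j*|f|$ on $\ell^p(\Z^D)$.

Fix $k\ge3$. Let $E,F\subseteq\Z^D$ be finite and non-empty with $|E|\le|F|$, and put $M=\max(M_0,|F|/|E|)$. Apply Lemma~\ref{L:pieces} with $A$ large in terms of $k$. The discarded indices contribute $O_k(|E|\log M)$ to $\sum_F\sup_j\nu_j*1_E$.

Fix an interval $\cJ$ and a piece $\omega$. Let $\Phi^*(t,w)=([M_1]t^iw^\alpha)_{(i,\alpha)\in I}$. By Lemma~\ref{L:pieces}(v), on the support of $\phi_\omega$ we have
\[
\Phi_\omega(t,w)=y_\omega+\mathsf L\,\Phi^*(t,w)+O(1),
\]
where $y_\omega\in\R^D$ and $\mathsf L:\R^I\to\R^D$ is linear of norm $O(1)$. Proposition~\ref{P:Lp} applies, with size $M_1^2$, to the datum with weight $\phi_\omega/\pi_\omega$ and polynomial $\Phi^*$. Call its smoothed measures $\mu_j^*$.

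Inequality \eqref{E:restricted} also holds on $\R^D$ for the images $\mathsf L_*\mu_j^*$. To see this, apply it to the preimages of the two sets under $y\mapsto x+\mathsf Ly$, restricted to large balls. Then integrate over $x\in\R^D$, use H\"older's inequality, and let the radii tend to infinity.

Let $F'=F+[0,1)^D$, and let $E'$ be the neighbourhood of $E+y_\omega$ of a large constant radius. Then $\nu_j^\omega*1_E(x)\le\pi_\omega\,(\mathsf L_*\mu_j^*)*1_{E'}(x')$ whenever $x'\in x+[0,1)^D$. Therefore
\[
\sum_F\sup_{j\in\cJ}\nu_j^\omega*1_E\ll_k\pi_\omega(\log M)^2|E|^{1-1/k}|F|^{1/k}.
\]
Sum over $\omega$ and $\cJ$, using $\nu_j\le\sum_\omega\nu_j^\omega$ and $\sum_\omega\pi_\omega=O(1)$. We get
\[
\sum_F\sup_j\nu_j*1_E\ll_k|E|^{1-2/k}|F|^{2/k}.
\]
For $|E|>|F|$ this is trivial. So the maximal operator is of restricted weak type $k/(k-2)$ for every $k\ge3$, and it is bounded on $\ell^\infty$. The Marcinkiewicz interpolation theorem completes the proof.
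\end{proof}

For convergence we have to pass from smooth cutoffs back to $1_\cF$. Run the proof of Lemma~\ref{L:factor}, using only those $\chi$, of any size, for which all non-constant coefficients of $\chi\circ h$ are integers. This gives $g=\eps h\rho$ with $\eps$ constant, where for every $K$ the map $h$ is $(K,N)$-irrational once $N$ is large.

In \eqref{E:orbits}, only finitely many cosets $\eps H\sigma$ meet a given bounded set. By Theorem~\ref{T:GT}, for every compactly supported Riemann integrable function $\varphi$ on $H$,
\begin{equation}\label{E:mean}
\sum_{w\in h(n)\Gamma'}\varphi(w)\quad\text{has mean value}\quad\int_H\varphi\quad\text{along every residue class},
\end{equation}
for a suitably normalized Haar measure. This applies to $\varphi(w)=1_\cF(\eps w\sigma)$, the indicator of a bounded semialgebraic set.

\begin{proof}[Proof of Theorem~\ref{T:main}(ii)]
By part (i) it suffices to treat $f\in L^1(\mu)\cap L^\infty(\mu)$.

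Inequality \eqref{E:variation}, applied to functions that are constant on the unit cubes centred at the points of $\Z^D$, gives the same inequality for $\nu_J$ on $\ell^2(\Z^D)$. After transference, for every compactly supported Lipschitz $\phi\ge0$ the averages
\[
\frac1N\sum_{n\le N}\ \sum_{w\in g(n)\Gamma}\phi(w)\,f(\mathsf S^{\Phi(n,w)}x)
\]
converge almost everywhere along $N=\lambda^j$. Take $\lambda=2^{1/m}$ for all $m\in\N$. The summands are bounded, so these averages converge almost everywhere along all $N$.

Let $\beta>0$. The cosets $\eps H\sigma$ that meet a fixed bounded neighbourhood of $\cF$ are finitely many closed sets, and any two of them are equal or disjoint. So we can choose $\phi$, supported in this neighbourhood, whose restriction to each of them is as close as we like to $1_\cF$ in $L^1$. By \eqref{E:orbits} and \eqref{E:mean}, we can arrange that
\[
\limsup_{N\to\infty}\frac1N\sum_{n\le N}\ \sum_{w\in g(n)\Gamma}|\phi(w)-1_\cF(w)|\le\beta .
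\]
Thus, almost everywhere, all limit points of $A_Nf(x)$ are within $\beta\norm f_\infty$ of one number. Let $\beta\to0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:wm}]
By Theorem~\ref{T:main} and the spectral theorem, it suffices to show that $e(-\xi u(n))$ has mean zero for all but countably many $\xi$.

Write $u(n)=\Phi_0(n,w_n)$ with $\Phi_0$ a real polynomial, and split the average according to \eqref{E:orbits}. By \eqref{E:mean} we may ignore the terms for which $1_\cF(\eps w\sigma)$ vanishes almost everywhere. For each other term, $\Phi_0(t,\eps w\sigma)$ has a non-zero coefficient $v$ of some degree $i\ge1$ in $t$. Otherwise $u$ would be bounded on a set of positive density.

Suppose that the average of this term does not tend to zero at $\xi$. By \eqref{E:mean}, the same is true with a suitable Lipschitz cutoff in place of $1_\cF(\eps w\sigma)$. Corollary~\ref{C:arcs}(i) then applies, for some $\lambda$ and $M$, with arbitrarily large $j$. It gives $\xi v\in\bigcup_K\Lambda(\theta,K)$, which is a countable set.
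\end{proof}

\subsection{Closing comments and problems}
Our theorems concern averages of a single function. For the multiple averages \eqref{E:multiple} we have treated only the nilfactor. Even for ordinary polynomials these are much harder; see \cite{Bo2} for two linear iterates, \cite{KMPWW} for distinct degrees, and \cite{OA} for linear iterates of a mixing transformation. Theorem~\ref{T:main}(i) reduces the next problem to any class of functions that is dense in the unit ball of $L^\infty(\mu)$ in the $L^2$ norm.

\begin{problem}
Do the averages \eqref{E:multiple} converge almost everywhere for all bounded functions and all integer valued generalized polynomials?
\end{problem}

The constant in Theorem~\ref{T:main}(i) is uniform in the coefficients, but the coefficients have to stay fixed while $N$ varies. So our results do not settle the pointwise problem of \cite{K} for coefficients that depend on $N$. A first case to consider is the following.

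\begin{problem}
For $0<a<1$, $d\ge2$ and bounded $f$, does $\frac1N\sum_{n\le N}f(T^{[n^d/N^a]}x)$ converge almost everywhere?
\end{problem}

\end{document}
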